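\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\bA}{\mathbb{A}}\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cZ}{\mathcal{Z}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\U}{\mathrm{U}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\As}{\mathrm{As}}
\newcommand{\BC}{\mathrm{BC}}\newcommand{\Wh}{\mathrm{Wh}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\half}{\tfrac12}\newcommand{\omu}{\overline{\mu}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Fourier--Jacobi periods on unitary groups beyond the tempered case}
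\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ichino--Ikeda formula for Fourier--Jacobi periods on unitary groups, in every corank, for all cuspidal representations with generic base-change. This removes the temperedness hypothesis from a theorem of Boisseau, Lu and Xue. For arbitrary cuspidal representations, we prove that a non-zero period forces the two Arthur parameters to form a relevant pair, as predicted by Gan, Gross and Prasad.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Gan--Gross--Prasad conjectures \cite{GGP1} characterize the non-vanishing of certain periods of cusp forms by that of a central $L$-value, and the refinement initiated by Ichino and Ikeda \cite{II} asks for an exact formula. On unitary groups, the Bessel case was established in a series of works including \cite{Zha,BPLZZ,BPCZ,BPC}. The Fourier--Jacobi case was established by Boisseau, Lu and Xue \cite{BLX2,BLX}, following Liu \cite{Liu} and Xue \cite{Xue1}.

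These results carry two hypotheses. The non-vanishing criterion requires the base-change to be generic. The exact formula requires in addition that every local component be tempered. That the first condition implies the second is a case of the Ramanujan conjecture, which is open. In this paper we remove the second hypothesis, and we prove the main structural prediction of \cite{GGP2} when the first one fails.

\subsection{Periods and parameters}

Let $E/F$ be a quadratic extension of number fields with quadratic character $\eta$, and let $\bA$ be the adeles of $F$. Fix a non-trivial character $\psi$ of $F\backslash\bA$ and a Hecke character $\mu$ of $E$ extending $\eta$. Let $W\subset V$ be non-degenerate skew-Hermitian spaces of dimensions $m$ and $n=m+2r$, such that $W^\perp=X\oplus X^*$ has a hyperbolic basis $(x_i,x_i^*)_{1\le i\le r}$. Let $U_r$ be the unipotent radical of the stabilizer of the flag defined by $x_1,\dots,x_r$. Put
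\[
\cU_W=\U(V)\times\U(W),\qquad \cH_W=U_r\rtimes\U(W)\subset\cU_W .
\]
Let $\nu^\vee$ be the Heisenberg--Weil representation of $\cH_W$ attached to $(\psi^{-1},\mu^{-1})$, and $\theta^\vee$ its theta series \cite[\S1.1]{BLX}. For a cuspidal representation $\sigma=\sigma_V\boxtimes\sigma_W$ of $\cU_W(\bA)$, the \emph{Fourier--Jacobi period} is
\[
\cP(\varphi,\phi)=\int_{[\cH_W]}\varphi(h)\theta^\vee(h,\phi)\,dh,\qquad \varphi\in\sigma,\quad\phi\in\nu^\vee .
\]
We call $\sigma_v$ \emph{distinguished} if $\Hom_{\cH_W(F_v)}(\sigma_v\otimes\nu_v^\vee,\C)\neq0$.

Put $G_k=\mathrm{Res}_{E/F}\GL_k$. For a representation $\tau$ of $G_k$, write $\tau_s=\tau|\det|_E^s$ and $\tau[b]=\tau_{(b-1)/2}\boxplus\dots\boxplus\tau_{(1-b)/2}$, with $\tau[0]=0$. The base-change of a discrete automorphic representation of a unitary group is an \emph{Arthur parameter} $\boxplus_{b\ge1}N_b[b]$, where each $N_b$ is a sum of unitary conjugate self-dual cuspidal representations. It is \emph{generic} if $N_b=0$ for $b\geq2$. We write $\Pi=\Pi_V\boxtimes\Pi_W$ for $\BC(\sigma)$, and $L(s,\Pi\otimes\omu)=L(s,\Pi_V\times\Pi_W\otimes\omu)$.

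\subsection{Local periods of almost tempered representations}\label{ss:local}

Fix a place $v$. Let $Q$ be a parabolic subgroup of $\cU_W$ over $F_v$ and $\rho$ an irreducible tempered representation of its Levi factor. The coordinates $\lambda_i$ of $\lambda\in\fa_{Q,\C}^*$ are the exponents of $|\det|$ on the general linear blocks. Set
\[
\Omega=\{\lambda\in\fa^*_{Q,\C}\;:\;|\Re\lambda_i|<\half\text{ for all }i\}.
\]
We realize the representations $\sigma_\lambda=I_Q(\rho_\lambda)$ on one space in the compact picture. Its inner product $\langle\cdot,\cdot\rangle$ pairs $\sigma_\lambda$ with $\sigma_{-\bar\lambda}$. Let $\Pi_\lambda$ be the representation of $G_n\times G_m$ induced from the base-change of $\rho_\lambda$. An irreducible $\sigma_\lambda$ with $\lambda\in\Omega$ is called \emph{almost tempered}.

If $\lambda$ is imaginary and $\sigma_\lambda$ is irreducible, we have the regularized integral of \cite[\S9.1]{BLX}
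\[
\alpha_\lambda(\varphi\otimes\phi,\varphi'\otimes\phi')=\int_{\cH_W(F_v)}^{\mathrm{reg}}\langle\sigma_\lambda(h)\varphi,\varphi'\rangle\langle\nu_v^\vee(h)\phi,\phi'\rangle_{L^2}\,dh .
\]

\begin{theorem}\label{thm:local}
The family $\alpha^\flat_\lambda=L(\half,\Pi_\lambda\otimes\omu)^{-1}\alpha_\lambda$ extends to a holomorphic family of continuous sesquilinear forms on $\Omega$. If $\lambda\in\Omega$ and $\sigma_\lambda$ is irreducible, then $\alpha^\flat_\lambda\neq0$ if and only if $\sigma_\lambda$ is distinguished.
\end{theorem}

The tempered case of the second assertion is \cite[Theorem~1.3]{BLX}.

\subsection{The Ichino--Ikeda formula}

Let $\sigma$ be cuspidal with generic base-change. We use Tamagawa measures, and we factorize the measure on $\cH_W(\bA)$, the Petersson product on $\sigma$ and the inner product on $\nu^\vee$. Each $\sigma_v$ is almost tempered, so its Langlands data present it as some $\sigma_{\lambda_v}$. Its inner product is then $\langle\cdot,A_v\cdot\rangle$ for an isomorphism $A_v:\sigma_{\lambda_v}\to\sigma_{-\bar\lambda_v}$. Put $\Delta=\prod_{i=1}^nL(i,\eta^i)$ and $\As^{n,m}=\As^{(-1)^n}\oplus\As^{(-1)^m}$, and define
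\[
\cP_v^\sharp(\varphi_v,\phi_v)=\Delta_v^{-1}L(1,\Pi_v,\As^{n,m})\,\alpha^\flat_{\lambda_v}(\varphi_v\otimes\phi_v,A_v\varphi_v\otimes\phi_v).
\]
For tempered $\sigma_v$ this is the normalized period of \cite{BLX}. For unramified data it equals $1$, by analytic continuation of the unramified formula of \cite{Xue1,Boi1}. Let $|S_\sigma|=2^d$, where $d$ is the total number of cuspidal summands of $\Pi_V$ and $\Pi_W$.

\begin{theorem}\label{thm:II}
Let $\sigma$ be a cuspidal representation of $\cU_W(\bA)$ with generic base-change $\Pi$. For all factorizable $\varphi\in\sigma$ and $\phi\in\nu^\vee$,
\[
|\cP(\varphi,\phi)|^2=\frac{\Delta}{|S_\sigma|}\,\frac{L(\half,\Pi\otimes\omu)}{L(1,\Pi,\As^{n,m})}\prod_v\cP_v^\sharp(\varphi_v,\phi_v).
\]
\end{theorem}

When all the $\sigma_v$ are tempered, this is \cite[Theorem~1.4]{BLX}.

\subsection{Arbitrary Arthur parameters}

Now let $\sigma$ be any cuspidal representation, and put $M=\Pi_V^\vee\otimes\mu$ and $N=\Pi_W$. Following \cite{GGP2}, the pair $(M,N)$ is \emph{relevant} if there are sums $P_k,Q_k$ ($k\geq0$) of unitary cuspidal representations, possibly empty, such that
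\begin{equation}\label{eq:relevant}
M=\mathop{\boxplus}_{k\ge0}\big(P_k[k+1]\boxplus Q_k[k]\big),\qquad N=\mathop{\boxplus}_{k\ge0}\big(P_k[k]\boxplus Q_k[k+1]\big).
\end{equation}
In its Fourier--Jacobi form, \cite[Conjecture~9.1]{GGP2} says that $\cP$ is non-zero on $\sigma\otimes\nu^\vee$ if and only if
\begin{enumerate}
\item[(a)] $(M,N)$ is relevant;
\item[(b)] every $\sigma_v$ is distinguished;
\item[(c)] $L(s+\half,\Pi\otimes\omu)/L(s+1,\Pi,\As^{n,m})$ does not vanish at $s=0$.
\end{enumerate}

\begin{theorem}\label{thm:relevance}
Let $\sigma$ be any cuspidal representation of $\cU_W(\bA)$ such that $\cP$ is non-zero on $\sigma\otimes\nu^\vee$.
\begin{enumerate}
\item The pair $(M,N)$ is relevant.
\item If at least one of $M$ and $N$ is generic, then $L(\half,P_0\times Q_0^\vee)\neq0$, and \emph{(c)} holds.
\end{enumerate}
\end{theorem}

If no cuspidal representation occurs both in some $M_a$ and in some $N_b$, relevance means that $M$ and $N$ are generic. The three theorems therefore give the following.

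\begin{coro}
The conjecture holds for every cuspidal $\sigma$ such that $(M,N)$ is not relevant, and for every cuspidal $\sigma$ such that $M$ and $N$ have no cuspidal representation in common.
\end{coro}

We do not prove the whole conjecture. What remains is the sufficiency of (a)--(c) for non-generic $\Pi$, and the necessity of (c) when neither $M$ nor $N$ is generic.

\subsection{Methods and earlier work}

\subsubsection{Generic parameters}
The proposal to define non-tempered local periods by analytic continuation is due to Ichino and Ikeda \cite{II}. A similar passage from tempered to generic representations was made by Lapid and Mao \cite{LM2} for Whittaker coefficients on metaplectic groups. The global comparison in \cite{BLX} does not use temperedness, so our task is mainly local. In corank zero we continue $\alpha_\lambda$ meromorphically, and locate its poles through the character identity of \cite{BLX2}. In positive corank we use the unfolding of \cite{BPC,Boi1,BLX}, which we invert by holomorphic sections.

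\subsubsection{Non-generic parameters}
For general linear groups the global conjecture of \cite{GGP2} was proved by Boisseau \cite{Boi2}. For classical groups, the global results we know of concern special families of parameters; see \cite{Haa,HK1,HK2} and the references there. For instance, Haan and Kwon \cite{HK2} prove relevance for $\mathrm{SO}_{2n}\times\mathrm{SO}_3$ with the trivial representation of $\mathrm{SO}_3$. For the local problem see \cite{CCW}.

We detect poles of Eisenstein series through their periods, as in the work of Ginzburg, Jiang and Rallis \cite{GJR} and of Jiang and Zhang \cite{JZ}. The new step is to iterate. The equations \eqref{eq:relevant} always have a unique solution in \emph{virtual} representations. Taking residues from the largest $k$ downwards, we construct a residual representation in whose parameter $Q_{k-1}$ is the coefficient of $[k]$. This forces $Q_{k-1}$ to be a genuine representation.

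\subsection{Organization of the paper}
Section~\ref{sec:prelim} states the results we quote. Part~\ref{part:1} proves Theorem~\ref{thm:local} in Sections~\ref{sec:zero} and~\ref{sec:positive}, and Theorem~\ref{thm:II} in Section~\ref{sec:II}. Part~\ref{part:2} is independent of Part~\ref{part:1}. It computes periods of Eisenstein series in Section~\ref{sec:Eis} and proves Theorem~\ref{thm:relevance} in Section~\ref{sec:res}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We write $\tau^c$ for the Galois conjugate of $\tau$, and $\tau^*=(\tau^c)^\vee$. The letter $S$ denotes a sufficiently large finite set of places. An $L$-function is complete unless it has a superscript $S$, and a star denotes a leading Laurent coefficient.

At Archimedean places, representations are smooth Fr\'echet representations of moderate growth, tensor products are completed, and linear forms are continuous. A family of forms is holomorphic if its values are. It is then equicontinuous on compact sets, by the Banach--Steinhaus theorem. An Archimedean family is meromorphic if it is locally a holomorphic family divided by a scalar holomorphic function. At finite places we only ask that its values be meromorphic, and holomorphic families of vectors take values in a finite-dimensional space.

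\subsection{Classification and multiplicities}\label{ss:class}
Like the proof of \cite[Theorem~1.4]{BLX}, our proofs rely on the endoscopic classification \cite{Mok,KMSW,CZ}. We use the following facts.
\begin{enumerate}
\item[(C1)] Every discrete automorphic representation of a unitary group has an Arthur parameter, which is determined by almost all of its local components \cite{JS}. If the parameter is generic, the representation has multiplicity one, and its local components are almost tempered and lie in the corresponding $L$-packets.
\item[(C2)] Standard modules with exponents in $\Omega$ are irreducible, as their parameters are generic (see \cite[\S9]{GI}). Unitary induction from a tempered block without conjugate self-dual constituent preserves irreducibility of tempered representations. Hence the $\lambda\in\Omega$ with $\sigma_\lambda$ reducible lie in a locally finite union of hyperplanes $\lambda_j=it$, $t\in\R$. The representation $\Pi_\lambda$ is irreducible and generic for all $\lambda\in\Omega$.
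\item[(C3)] (Local Gan--Gross--Prasad conjecture \cite{GGP1,GI,Xue2,Ch}.) For $\lambda\in\Omega$ with $\sigma_\lambda$ irreducible, $\dim\Hom_{\cH_W}(\sigma_\lambda\otimes\nu^\vee,\C)$ is at most $1$ and does not depend on $\lambda$. A generic $L$-packet has at most one distinguished member.
\end{enumerate}

\subsection{Relative characters in corank zero}\label{ss:char}
Let $V=W$, so that $\nu^\vee$ is the Weil representation $\omega^\vee_V$, realized on $\cS(Y^\vee)$. Fix a place and drop it from the notation. For tempered $\sigma$ with local period $\alpha$, put
\[
J_\sigma(f\otimes\phi_1\otimes\phi_2)=\sum_\varphi\alpha(\sigma(f)\varphi\otimes\phi_1,\varphi\otimes\overline{\phi_2}),\qquad
I_\Pi(f'\otimes\Phi)=\sum_{w}Z(\Pi(f')w,\Phi,0)\overline{\beta(w)}.
\]
The sums run over orthonormal bases of $\sigma$ and of the Whittaker model of $\Pi=\BC(\sigma)$, whose inner product is given by integration over the mirabolic subgroup. Here $Z(w,\Phi,t)$ is the Rankin--Selberg integral for $L(\half+t,\Pi\otimes\omu)$, and $\beta$ is the local Flicker--Rallis integral over the mirabolic subgroup of $\GL_n(F)^2$ \cite[\S6.2]{BLX}. These distributions extend continuously to $\cS(\cU_V\times Y^\vee\times Y^\vee)$ and $\cS(G_n^2\times E^n)$. We need the following properties of matching between these two spaces (\cite{BLX2}; see \cite[Theorems~6.1 and~6.4]{BLX}).
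\begin{enumerate}
\item[(T1)] On each side the transferable functions are dense. At finite places all functions are transferable.
\item[(T2)] If $f$ and $f'$ match and $\sigma$ is tempered and distinguished, then $J_\sigma(f)=\kappa_VI_{\BC(\sigma)}(f')$. The constant $\kappa_V$ is non-zero. For global $V$ and the measures of \cite[\S3.3]{BLX}, we have $\prod_{v\in S}\kappa_{V,v}=1$.
\end{enumerate}

\subsection{Unfolding}\label{ss:unfold}
Let $r\ge1$, and keep a fixed place. Let $\tau$ be an irreducible generic representation of $G_r=\GL(X)$ with Whittaker functional $\Wh$. Let $P(X)$ be the stabilizer of $X$, and put $\Sigma_s=\sigma_V\boxtimes I_{P(X)}(\tau_s\boxtimes\sigma_W)$. We realize $\omega_V^\vee$ on the Schwartz functions from $X^*$ to $\nu^\vee$. For $\ell\in\Hom_{\cH_W}(\sigma\otimes\nu^\vee,\C)$, define a functional on $\Sigma_s\otimes\omega_V^\vee$ by
\[
\cZ_s(\ell)(\varphi_V\otimes f_s\otimes\Phi)=\int_{\cH_W\backslash\U(V)}(\Wh\otimes\ell)\big(\sigma_V(h)\varphi_V\otimes f_s(h)\otimes(\omega_V^\vee(h)\Phi)(x_r^*)\big)\,dh .
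\]
With $M=\Pi_V^\vee\otimes\mu$ and $\epsilon=(-1)^n$, put
\begin{equation}\label{eq:R}
R(s,\tau,N)=\frac{L(\half+s,\tau\times M^\vee)}{L(1+s,\tau\times N^\vee)L(1+2s,\tau,\As^\epsilon)} .
\end{equation}
The next statements are Propositions~9.3 and~9.4, Theorem~9.6, and Proposition~10.1 with Corollary~10.3 in \cite{BLX}. The second and third come from \cite{Boi1}.
\begin{enumerate}
\item[(U1)] The integral $\cZ_s(\ell)$ converges absolutely for $\Re s\gg0$, and for $\Re s>-\half$ if $\sigma$ and $\tau$ are tempered.
\item[(U2)] Let $\sigma$ and $\tau$ be tempered and $s\in i\R$. Write the local period of $\sigma$ as $\ell\otimes\bar\ell$, and normalize $\Wh$ so that $\Wh\otimes\overline{\Wh}$ is the local Whittaker period. Then the local period of $\Sigma_s$ is $c\,\cZ_s(\ell)\otimes\overline{\cZ_s(\ell)}$. The constant $c>0$ depends only on measures, and globally $\prod_{v\in S}c_v=\Delta_{G_r}^{S,*}:=\zeta_E^{S,*}(1)\prod_{i=2}^r\zeta_E^S(i)$.
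\item[(U3)] For irreducible unramified data and $\Re s\gg0$, the value of $\cZ_s(\ell)$ on the spherical vector is $R(s,\tau,\Pi_W)$ times that of $\Wh\otimes\ell$.
\item[(U4)] Let $\sigma$ and $\tau$ be global and cuspidal, and let $\Wh$ be the global Whittaker coefficient. Realize $\Sigma_s$ by Eisenstein series. For $\Re s\gg0$, its corank-zero period on vectors unramified outside $S$ is $R^S(s,\tau,\Pi_W)\cZ_{S,s}(\cP)$, where $\cZ_{S,s}$ is the above integral over $F_S$. If $\cP\neq0$, this is not identically zero.
\end{enumerate}

\part{The Ichino--Ikeda formula for generic parameters}\label{part:1}

\section{Local periods in corank zero}\label{sec:zero}

In this section and the next, $F$ is local and $E$ is a field or $F\times F$. Here we assume $V=W$.

\subsection{Meromorphic continuation}
Let $\Xi$ be the Harish-Chandra function of $\cU_V$ and $\varsigma$ a logarithmic height. The coefficients of $\sigma_\lambda$ are $O(\Xi e^{C\|\Re\lambda\|\varsigma})$. By \cite[Lemma~9.1]{BLX}, those of $\omega_V^\vee$ are $O(e^{-\varepsilon\varsigma})$ for some $\varepsilon>0$, and $\Xi e^{-\varepsilon\varsigma}$ is integrable on $\U(V)$ for all $\varepsilon>0$. Thus $\alpha_\lambda$ converges and is holomorphic for small $\Re\lambda$.

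\begin{lemma}\label{lem:mero}
The family $\alpha_\lambda$ extends meromorphically to $\fa_{Q,\C}^*$.
\end{lemma}

\begin{proof}
We use the Cartan decomposition of $\U(V)$, after averaging both vectors over the maximal compact subgroup $K$.

Suppose that $F$ is $p$-adic. We must continue sums of the form
\[
\sum_a\mathrm{vol}(KaK)\langle\sigma_\lambda(a)\varphi,\varphi'\rangle\langle\omega_V^\vee(a)\phi,\phi'\rangle
\]
over the dominant elements of a lattice. Let $e_J$ be the projector onto the vectors fixed by a small open subgroup $J$ with an Iwahori factorization. The matrices $T_\lambda(a)=e_J\sigma_\lambda(a)e_J$ are entire in $\lambda$ and multiplicative in dominant $a$. In the mixed model, the Weil coefficient is a finite sum of products of functions of one coordinate of $a$, each of which is geometric near $0$ and near $\infty$. The volume is geometric on each open face of the dominant cone. So we can partition this cone into finitely many translates of free monoids, with dominant generators $a_i$, on which both scalar factors are geometric. Each piece is summed by a product of matrices $(1-c_iT_\lambda(a_i))^{-1}$, which is meromorphic.

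Suppose that $F$ is Archimedean. We use differential equations, in the spirit of \cite{CM}. The Jacobian of the Cartan decomposition is a linear combination of exponentials. Cut the positive chamber into simplicial cones on which the weights of the split torus on $V$ have constant sign. Fix one of them, with edges $H_1,\dots,H_k$. For $x,x'\in\sigma_\lambda\otimes\omega_V^\vee$ put
\[
B(\lambda,\xi;x,x')=\int_{\R_+^k}e^{\xi(H)}\langle\exp(H)x,x'\rangle\,dt,\qquad H=\textstyle\sum_it_iH_i .
\]
This converges when all $\Re\xi(H_i)$ are sufficiently negative, locally uniformly in $\lambda$.

We claim that for each $i$ there is an identity of operators
\begin{equation}\label{eq:ode}
p_i(\lambda,H_i)=\textstyle\sum_jX_jY_j .
\end{equation}
Here $p_i(\lambda,T)$ is a product of factors $T-e(\lambda)$ with $e$ affine, and the $Y_j$ are continuous operators, polynomial in $\lambda$. Each $X_j$ lies in the complexified Lie algebra of $\cU_V$ or of the Heisenberg group, and has weight $-\beta_j$, where $\beta_j\geq0$ on the cone and $\beta_j(H_i)>0$.

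Indeed, write $H_i=H'+H''$ for the actions on $\sigma_\lambda$ and $\omega_V^\vee$. Let $\bar{\mathfrak n}\oplus\mathfrak m\oplus\mathfrak n$ be the decomposition of the complexified Lie algebra $\mathfrak g$ of $\cU_V$ according to the sign of $\mathrm{ad}\,H_i$. Every $z\in Z(\mathfrak g)$ is congruent modulo $\bar{\mathfrak n}U(\mathfrak g)$ to its Harish-Chandra image in $Z(\mathfrak m)$, and $H_i\in Z(\mathfrak m)$ is integral over these images. Hence $p(\lambda,H')\in\sigma_\lambda(\bar{\mathfrak n}U(\mathfrak g))$, where the roots of $p$ are, up to a shift, the values at $H_i$ of the Weyl conjugates of the infinitesimal character. In a symplectic basis of weight vectors, $H''$ is a constant $c_0$ plus a linear combination of products $XY$ of Heisenberg operators, with $X$ of weight negative on $H_i$. Finally, $p(\lambda,H_i-c_0)-p(\lambda,H')$ is divisible by $H''-c_0$. This proves \eqref{eq:ode}.

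Integrating by parts in $t_i$, we get
\[
p_i(\lambda,-\xi(H_i))B(\lambda,\xi;x,x')=\sum_jB(\lambda,\xi-\beta_j;Y_jx,X_j^*x')+(\text{boundary terms}).
\]
The boundary terms are integrals of the same kind over the face $t_i=0$. The shift by $\beta_j$ lowers $\Re\xi(H_i)$ by a fixed amount and raises no $\Re\xi(H_l)$. By iteration and induction on $k$, the family $B$ is meromorphic in $(\lambda,\xi)$, with poles on a locally finite union of hyperplanes.

Let $\xi_0$ be an exponent of the Jacobian. The estimates above show that $B$ converges near $i\fa_Q^*\times\{\xi_0\}$. So no polar hyperplane contains the slice $\xi=\xi_0$, and $B$ restricts to a meromorphic family on it.
\end{proof}

\subsection{The general linear side}
Let $w_\lambda(\varphi)$ be the Whittaker function of $\varphi\in\Pi_\lambda$ given by the Jacquet integral. It is entire in $\lambda$.

\begin{lemma}\label{lem:GL}
The family $I^\flat_\lambda=L(\half,\Pi_\lambda\otimes\omu)^{-1}I_{\Pi_\lambda}$ extends to a holomorphic family of continuous distributions on $\Omega$, none of which is zero. If $\Pi_\lambda$ is unitary, then $I_\lambda^\flat$ is given by the formula of \S\ref{ss:char}, with $Z$ replaced by the value $Z^\flat$ at $t=0$ of $Z(\cdot,\cdot,t)/L(\half+t,\Pi_\lambda\otimes\omu)$.
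\end{lemma}

\begin{proof}
The gauge estimates for $w_\lambda(\varphi)$ are locally uniform in $\lambda$ \cite[\S2]{BP}. Put $\vartheta=\max|\Re\lambda_i|<\half$. After the Iwasawa decomposition, they bound the integrands of $\beta(w_\lambda(\varphi))$ and $\langle w_\lambda(\varphi),w_{-\bar\lambda}(\varphi')\rangle$ by $|\det|^{1-2\vartheta-\varepsilon}$ times a function decreasing rapidly in the simple roots. Both integrals are therefore holomorphic on $\Omega$. The first is a non-zero functional, because the Kirillov model contains all compactly supported functions \cite{GK,Kem}. On $i\fa_Q^*$ the second equals $c_1\langle\varphi,\varphi'\rangle$, with $c_1>0$ independent of $\lambda$ \cite[Appendix~A]{FLO}. The same equality then holds on $\Omega$.

Consider $Z(w_\lambda(\varphi),\Phi,t)/L(\half+t,\Pi_\lambda\otimes\omu)$. For fixed $\lambda\in\Omega$, it is entire in $t$, continuous in $(\varphi,\Phi)$, and not identically zero at $t=0$ \cite{JPSS,Jac}. Locally in $\lambda$, it is jointly holomorphic for $\Re t\gg0$. By Hartogs' lemma it is holomorphic on $\Omega\times\C$.

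The required extension is
\[
I^\flat_\lambda(f'\otimes\Phi)=c_1^{-1}\sum_\varphi Z^\flat\big(w_\lambda(\Pi_\lambda(f')\varphi),\Phi\big)\overline{\beta(w_{-\bar\lambda}(\varphi))},
\]
with $\varphi$ in an orthonormal basis for $\langle\cdot,\cdot\rangle$. This is the value of $c_1^{-1}Z^\flat\otimes\bar\beta$ on the kernel of $\Pi_\lambda(f')$, which is entire in $\lambda$ and continuous in $f'$. It is non-zero because $\Pi_\lambda$ is irreducible. In the unitary case, the $w_\lambda(\varphi)$ and $c_1^{-1}w_{-\bar\lambda}(\varphi)$ are dual bases of the Whittaker model, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local} in corank zero}
If the tempered irreducible $\sigma_\lambda$ are not distinguished, then $\alpha_\lambda=0$ identically and we conclude by (C3). Assume that they are distinguished.

Define $J^\flat_\lambda$ by the formula of \S\ref{ss:char}, with $\alpha^\flat_\lambda$ in place of $\alpha$ and a basis orthonormal for $\langle\cdot,\cdot\rangle$. By Lemma~\ref{lem:mero} it is a meromorphic family of continuous distributions. By (T2) and analytic continuation,
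\begin{equation}\label{eq:JI}
J^\flat_\lambda(f)=\kappa_VI^\flat_\lambda(f')\quad\text{on }\Omega,\text{ for all matching }f,f'.
\end{equation}

Suppose that $\alpha^\flat_\lambda$ has an irreducible polar divisor $D$ in $\Omega$. Each hyperplane in (C2) meets $i\fa_Q^*$, near which $\alpha^\flat_\lambda$ is holomorphic, so $D$ is not one of them. At a general point of $D$, the representation $\sigma_\lambda$ is therefore irreducible and the leading coefficient of $\alpha^\flat$ along $D$ is non-zero. By irreducibility, the operators $\sigma_\lambda(f)$ span a dense space of kernels. So the corresponding coefficient of $J^\flat$ is a non-zero continuous distribution. By \eqref{eq:JI} and Lemma~\ref{lem:GL} it vanishes on all transferable functions, contradicting (T1). In the $p$-adic case we apply this argument with $\phi_1$, $\phi_2$ and the level fixed.

Thus $\alpha_\lambda^\flat$ is holomorphic on $\Omega$. By (T1) and Lemma~\ref{lem:GL}, for each $\lambda\in\Omega$ the right side of \eqref{eq:JI} is non-zero for some transferable $f'$. Hence $\alpha^\flat_\lambda\neq0$. \qed

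\section{Local periods in positive corank}\label{sec:positive}

Let $r\geq1$ and fix a tempered $\tau$. Apply \S\ref{ss:unfold} to $\sigma_\lambda$ to get a family $\Sigma_{\lambda,s}$ in corank zero. Let $\widetilde\alpha_{\lambda,s}$ be its local period, which is meromorphic by Lemma~\ref{lem:mero}.

\subsection{Inverting the unfolding}

\begin{lemma}\label{lem:section}
Let $x=\varphi_V\otimes\varphi_W\otimes\phi$. There is an entire family $y_{\lambda,s}(x)\in\Sigma_{\lambda,s}\otimes\omega_V^\vee$ such that
\[
\cZ_s(\ell)(y_{\lambda,s}(x))=\ell(x)
\]
for all $\lambda$, $s$ and $\ell\in\Hom_{\cH_W}(\sigma_\lambda\otimes\nu^\vee,\C)$ for which $\cZ_s(\ell)$ converges absolutely.
\end{lemma}

\begin{proof}
We apply the theorem of Dixmier and Malliavin \cite{DM} to the Fr\'echet space of entire sections of a holomorphic family of representations of a group $G$. It shows that every entire section is a finite sum of sections $\int_G\xi(g)\,g\cdot z\,dg$, with $\xi\in C_c^\infty(G)$ and $z$ entire. In the $p$-adic case this is obvious. Absolutely convergent integrals are continuous in their data by the Banach--Steinhaus theorem, so we may use completed tensor products.

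Let $N_r\subset G_r$ be the upper unitriangular subgroup, and put $\chi_s=|\det|^{s+1/2}\omu\,\delta_{P(X)}^{-1/2}$. The integral $\cZ_s(\ell)$ is the integral over $h\in P(X)\backslash\U(V)$ of $\mathcal Y(f_s(h)\otimes h\cdot(\varphi_V\otimes\Phi))$, where
\[
\mathcal Y(w\otimes\varphi_W\otimes\varphi_V\otimes\Phi)=\int_{N_r\backslash G_r}\Wh(\tau(g)w)\,\ell\big(\sigma_V(g)\varphi_V\otimes\varphi_W\otimes\Phi(g^*x_r^*)\big)\chi_s(g)\,dg .
\]
Let $\bar N$ be the unipotent radical opposite to $P(X)$. Take $f_s$ supported in $P(X)\bar N$, with $f_s(\bar n)=\xi(\bar n)\,w\otimes\varphi_W$. Then $\cZ_s(\ell)$ becomes $\mathcal Y$, with $\varphi_V\otimes\Phi$ convolved by $\xi$. By \cite{DM} for $\bar N$, the value of $\mathcal Y$ on any entire section is the value of $\cZ_s(\ell)$ on an entire section.

Next let $C\subset G_r$ be the group of matrices which agree with the identity outside the last row, and let $\bar B$ be the lower triangular subgroup of $G_{r-1}$. The set $\bar BC$ is open and of full measure in $N_r\backslash G_r$. The map $g\mapsto g^*x_r^*$ is left $\bar B$-invariant and identifies $C$ with an open subset of $X^*$. Take $\Phi=\xi\otimes\phi$ with $\xi\in C_c^\infty(C)$, and apply \cite{DM} to $C$ acting on $\tau\otimes\sigma_V\otimes\chi_s$. We find that the values of $\mathcal Y$ on entire sections include those of
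\[
\mathcal X(w\otimes\varphi_V')=\int_{\bar B}\Wh(\tau(b)w)\,\ell\big(\sigma_V(b)\varphi'_V\otimes\varphi_W\otimes\phi\big)\chi_s'(b)\,db,
\]
where $\chi'_s$ is $\chi_s$ times a modulus character.

Finally, $b\mapsto\Wh(\tau(b)w)$ can be any element of $C_c^\infty(\bar B)$ \cite{GK,Kem}. By \cite{DM} for $\bar B$ acting on $\sigma_V\otimes\chi'_s$, the number $\ell(x)$ is the value of $\mathcal X$ on an entire section. None of these choices depends on $\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\subsubsection{Holomorphy}
Put $\gamma_{\lambda,s}=L(\half,\Pi_\lambda\otimes\omu)^{-1}\widetilde\alpha_{\lambda,s}$. Then $\gamma_{\lambda,s}=D(\lambda,s)\widetilde\alpha^\flat_{\lambda,s}$, where
\[
D(\lambda,s)=L(\half+s,\tau\times\Pi_{V,\lambda}\otimes\omu)\,L(\half-s,\tau^*\times\Pi_{V,\lambda}\otimes\omu).
\]
The function $D$ is holomorphic and non-zero near $\Omega\times i\R$. By Section~\ref{sec:zero}, $\gamma$ is holomorphic there. For pure tensors $x,x'$, (U1), (U2) and Lemma~\ref{lem:section} give
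\begin{equation}\label{eq:gamma}
c\,\alpha^\flat_\lambda(x,x')=\gamma_{\lambda,s}\big(y_{\lambda,s}(x),y_{-\bar\lambda,-\bar s}(x')\big)
\end{equation}
when $(\lambda,s)$ is imaginary and $\sigma_\lambda$ is irreducible. This extends $\alpha_\lambda^\flat(x,x')$ holomorphically to $\Omega$, and \eqref{eq:gamma} remains true by continuation.

The forms $\alpha^\flat_\lambda$ are separately continuous in their four arguments on a dense open subset of $i\fa_Q^*$. Their Taylor coefficients at such a point, and the sums of their Taylor series, are pointwise limits of separately continuous forms. By the Banach--Steinhaus theorem along a chain of polydiscs, $\alpha_\lambda^\flat$ is continuous for every $\lambda\in\Omega$. Its invariance follows by continuation. In particular $\alpha^\flat_\lambda\neq0$ implies that $\sigma_\lambda$ is distinguished.

\subsubsection{Non-vanishing}
Let $\sigma_{\lambda_0}$ be irreducible and distinguished, and suppose that $\alpha^\flat_{\lambda_0}=0$. By (C3) and \cite[Theorem~1.3]{BLX}, $\alpha^\flat$ is not identically zero, and so neither is $\gamma$. By (C2) we can choose $s_0\in i\R$ with $\Sigma_{\lambda_0,s_0}$ irreducible. Section~\ref{sec:zero} then provides pure tensors $u,u'$ with $\gamma_{\lambda_0,s_0}(u,u')\neq0$.

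Choose a complex line $\lambda(z)$, with $\lambda(0)=\lambda_0$, on which $\alpha^\flat$ is not identically zero. Let $k\geq1$ be the least order of vanishing at $z=0$ of the functions $\alpha^\flat_{\lambda(z)}(x,x')$, and fix $x,x'$ attaining it. Let $y,y'$ be the two sections in \eqref{eq:gamma}. For imaginary parameters we have
\[
\gamma_{\lambda,s}(u,y')=c\,\cZ_s\big(\alpha^\flat_\lambda(\cdot,x')\big)(u).
\]
By (U1) this identity extends to $\Re s\geq0$, for general imaginary $\lambda$.

For $\lambda$ in a compact subset of $\Omega$, the forms $\alpha^\flat_\lambda(\cdot,x')$ are equicontinuous, so their coefficients have uniformly moderate growth. The Iwasawa decomposition reduces $\cZ_s$ to an integral over the diagonal torus of $G_r$, on which the Whittaker function and $\Phi$ decrease rapidly in $t_i/t_{i+1}$ and $t_r$. Thus $\cZ_s$ converges uniformly in such $\lambda$ for $\Re s\gg0$. Taking the compact set convex and large, we extend the identity to $\lambda$ near $\lambda_0$ and $\Re s\gg0$.

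It follows that the meromorphic function $\gamma_{\lambda(z),s}(u,y')$ of $(z,s)$ has order at least $k$ along the divisor $z=0$. The same argument with $\Re s\ll0$ applies to $\gamma_{\lambda(z),s}(y,u')$. Multiplicity one at general imaginary points gives the identity
\[
\gamma(u,u')\gamma(y,y')=\gamma(u,y')\gamma(y,u').
\]
By \eqref{eq:gamma}, $\gamma(y,y')$ has order exactly $k$ along $z=0$. Hence $\gamma(u,u')$ has order at least $k\geq1$. This contradicts the fact that it is holomorphic and non-zero at $(0,s_0)$. \qed

\section{Proof of the Ichino--Ikeda formula}\label{sec:II}

Let $\sigma$ be as in Theorem~\ref{thm:II}. If some $\sigma_v$ is not distinguished, both sides vanish. We assume that all are distinguished.

If $r=0$, put $\Sigma=\sigma$. If $r\geq1$, choose an everywhere tempered cuspidal representation $\tau$ of $G_r$, no unramified twist of which is conjugate self-dual. One may take an automorphic induction from a cyclic extension, twisted by a character which is very ramified at one split place. Put $\Sigma=\Sigma_s$, with $s\in i\R$ outside a countable set, so that $R^S(s,\tau,\Pi_W)$ is finite and non-zero, and $\tau_s$ has no conjugate self-dual constituent at any non-split place. Then each $\Sigma_v$ is irreducible, almost tempered and distinguished. Let $\widetilde\Pi$ be the base-change of $\Sigma$, let $\widetilde\cP$ be its corank-zero period, and let $\widetilde A_v$ be induced by $A_v$.

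\subsection{Corank zero}

\begin{prop}\label{prop:zero}
Let $y,y'\in\Sigma\otimes\omega_V^\vee$ be factorizable, and equal to the unit spherical vector outside $S$. Then
\begin{equation}\label{eq:zero}
\widetilde\cP(y)\overline{\widetilde\cP(y')}=\frac{\Delta^S}{|S_\sigma|}\,\frac{L(\half,\widetilde\Pi\otimes\omu)}{L^{S,*}(1,\widetilde\Pi,\As^{n,n})}\prod_{v\in S}\widetilde\alpha_v^\flat(y_v,\widetilde A_vy'_v).
\end{equation}
\end{prop}

\begin{proof}
We follow \cite[\S7.2]{BLX}, at first with the local measures used there. Let $f=\otimes_{v\in S}f_v$ match $f'$, with zero test functions on the other skew-Hermitian spaces, and take the standard functions outside $S$. Define the global character $J_\Sigma$ as in \S\ref{ss:char}, with $\widetilde\cP\otimes\overline{\widetilde\cP}$ in place of $\alpha$. The parameter $\widetilde\Pi$ is regular in the sense of \cite[\S3.4]{BLX}. The comparison \cite[Theorem~6.5]{BLX}, which has no temperedness hypothesis, reads
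\[
\sum_{\Sigma'}J_{\Sigma'}(f)=|S_\sigma|^{-1}I_{\widetilde\Pi}(f').
\]
Here $I_{\widetilde\Pi}$ is the global analogue of the distribution $I$ in \S\ref{ss:char}, and $\Sigma'$ is built like $\Sigma$ from a cuspidal $\sigma'$ with base-change $\Pi$. A non-zero term has all its local components distinguished. By (C1) and (C3), only $\Sigma'=\Sigma$ can contribute.

The Euler factorizations of the Rankin--Selberg integral, of the Flicker--Rallis functional and of the Petersson product, recalled in \cite[\S7.2.2]{BLX}, hold for unitary generic local components. By the last assertion of Lemma~\ref{lem:GL}, they give
\[
I_{\widetilde\Pi}(f')=\frac{L(\half,\widetilde\Pi\otimes\omu)}{L^{S,*}(1,\widetilde\Pi,\As^{n,n})}\prod_{v\in S}I_v^\flat(f'_v).
\]
By \eqref{eq:JI} and (T2), the last product is $\prod_{v\in S}J^\flat_v(f_v)$. By (T1), the resulting formula for $J_\Sigma(f)$ holds for all $f$. Since $\otimes_{v\in S}\Sigma_v$ is irreducible, it is equivalent to the corresponding identity of sesquilinear forms. Passing to the factorization of the Tamagawa measure with volume one on integral points outside $S$ introduces the factor $\Delta^S$.
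\end{proof}

For $r=0$ this is Theorem~\ref{thm:II}.

\subsection{Positive corank}
Put $x=\varphi\otimes\phi$, and for $v\in S$ take
\[
y_v=y_{\lambda_v,s}(x_v),\qquad y_v'=\widetilde A_v^{-1}y_{-\bar\lambda_v,s}(A_vx_v).
\]
Both are entire in $s$. Since $\cZ_s$ is functorial in $\sigma_v$, the functional $\cZ_s(\ell)$ takes the value $\ell(x_v)$ on both.

On vectors which are spherical of norm one outside $S$, the global Whittaker coefficient is $b\otimes_{v\in S}\Wh_v$, where $|b|^2=\Delta_{G_r}^{S,*}/L^{S,*}(1,\tau\times\tau^\vee)$ by \cite[\S4]{LM1}. By (U4),
\[
\widetilde\cP(y)=\widetilde\cP(y')=b\,R^S(s,\tau,\Pi_W)\cP(x)
\]
for $\Re s\gg0$, and hence for our imaginary $s$ by continuation. By \eqref{eq:gamma},
\[
\widetilde\alpha^\flat_v(y_v,\widetilde A_vy_v')=c_vD_v(\lambda_v,s)^{-1}\alpha^\flat_{\lambda_v}(x_v,A_vx_v).
\]
Expanding the $L$-functions of $\widetilde\Pi=\Pi_V\boxtimes(\tau_s\boxplus\Pi_W\boxplus\tau^*_{-s})$, we have for $s\in i\R$
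\[
\frac{L(\half,\widetilde\Pi\otimes\omu)\prod_{v\in S}D_v(\lambda_v,s)^{-1}}{L^{S,*}(1,\widetilde\Pi,\As^{n,n})}=\frac{L(\half,\Pi\otimes\omu)\,|R^S(s,\tau,\Pi_W)|^2}{L^S(1,\Pi,\As^{n,m})L^{S,*}(1,\tau\times\tau^\vee)} .
\]
Substitute these three formulae in \eqref{eq:zero}, use $\prod_{v\in S}c_v=\Delta_{G_r}^{S,*}$, and cancel $|bR^S|^2$. We obtain
\[
|\cP(x)|^2=\frac{\Delta^S}{|S_\sigma|}\frac{L(\half,\Pi\otimes\omu)}{L^S(1,\Pi,\As^{n,m})}\prod_{v\in S}\alpha^\flat_{\lambda_v}(x_v,A_vx_v),
\]
which is Theorem~\ref{thm:II}. \qed

\part{Non-generic parameters}\label{part:2}

We now treat the two factors symmetrically. Let $V$ and $W$ be skew-Hermitian spaces in the same Witt tower, \emph{either of which may be the larger}. Let $\sigma$ be a cuspidal representation of $\U(V)$, and put $M=\BC(\sigma)^\vee\otimes\mu$ and $\epsilon=(-1)^{\dim V}$. For an automorphic representation $\pi$ of $\U(W)$, we write $\cP(\sigma,\pi)$ for the Fourier--Jacobi period of the pair. We keep the notation \eqref{eq:R}.

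\section{Periods of Eisenstein series on the larger group}\label{sec:Eis}

In this section $V\subset W$. Let $r\geq1$ be arbitrary and $W'=X\oplus W\oplus X^*$, with $X$ spanned by $x_1,\dots,x_r$. Let $x_{r+1},\dots,x_l$ be the isotropic vectors defining the Fourier--Jacobi group $H_0$ of $V\subset W$. The vectors $x_1,\dots,x_l$ define the group $H=U_l\rtimes\U(V)$ of $V\subset W'$. If $N(X)$ is the unipotent radical of $P(X)$, then
\[
H=N(X)\rtimes(N_r\times H_0).
\]
We induce $\tau_s\boxtimes\pi$ from the \emph{opposite} parabolic subgroup $P(X^*)$, viewing $\tau$ as a representation of $\GL(X^*)$. For an $H_0$-invariant functional $\ell$ on $\pi\otimes\sigma\otimes\nu^\vee$, put
\[
\cJ_s(\ell)(f_s\otimes\varphi\otimes\phi)=\int_{N(X)}(\Wh\otimes\ell)\big(f_s(u)\otimes\varphi\otimes\nu^\vee(u)\phi\big)\,du .
\]
This is $H$-invariant when it converges. Integrals of this type are familiar from \cite{GRS,GJRS,JZ}. We give proofs because we need them for non-cuspidal $\pi$.

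\subsection{The unramified computation}
We work at an unramified place. We say that $\ell$ has moderate growth if $\ell(\pi(g)v\otimes\varphi\otimes\nu^\vee(u)\phi)$ is polynomially bounded in $g\in\U(W)$ and $u\in N(X)$, for all $v,\varphi,\phi$. Then $\cJ_s(\ell)$ converges for $\Re s\gg0$, and has moderate growth on $\U(W')$.

\begin{lemma}\label{lem:unram}
Let $\sigma,\pi,\tau$ be irreducible and unramified, with $\tau$ generic, and let $N=\BC(\pi)$. If $\ell$ has moderate growth and $\Re s\gg0$, the value of $\cJ_s(\ell)$ on the spherical vector is $R(s,\tau,N)$ times that of $\Wh\otimes\ell$.
\end{lemma}

\begin{proof}
First let $r=1$ and $\chi=\tau_s$. We may take $s$ general, so that $I(\chi\boxtimes\pi)$ is irreducible \cite{Sau}. Let $\ell^\circ$ be the spherical value of $\ell$. Let $a(t)\in\GL(X)$ multiply $x_1$ by $t$, and put
\[
A(t)=\delta_{P(X)}^{-1/2}(a(t))\,\cJ_s(\ell)(a(t)f^\circ\otimes\varphi^\circ\otimes\phi^\circ).
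\]
We find $A(1)$ by computing the behaviour of $A$ near $0$ in two ways.

A change of variables gives
\[
A(t)=\chi^*(t)\int_{N(X)}\ell\big(f^\circ(u)\otimes\varphi^\circ\otimes\nu^\vee(a(t)ua(t)^{-1})\phi^\circ\big)\,du .
\]
So $A/\chi^*$ is bounded for integral $t$. By dominated convergence and the Gindikin--Karpelevich formula,
\begin{equation}\label{eq:limit}
\lim_{t\to0}\frac{A(t)}{\chi^*(t)}=\frac{L(0,\chi\times N^\vee)L(0,\chi,\As^\epsilon)}{L(1,\chi\times N^\vee)L(1,\chi,\As^\epsilon)}\,\ell^\circ .
\end{equation}

On the other hand, apply (U3) to the functional $\cJ_s(\ell)$ for the pair $V\subset W'$, with an auxiliary unramified representation of $G_l$. By the Casselman--Shalika formula, this is an identity of power series in the Satake parameters of that representation, whose left side is a sum of Schur polynomials. At each place of $E$, set all the parameters but one equal to zero. Only partitions with one row survive. Absorbing $\omu|\cdot|^{1/2}$ into the remaining character $\xi$, we obtain
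\[
\sum_{t}A(t)\xi(t)=A(1)\,\frac{L(0,\xi\chi^*)L(0,\xi\chi)L(0,\xi\times N)}{L(\half,\xi\times M)L(0,\xi,\As^{-\epsilon})},
\]
where $t$ runs over the integral elements of $E^\times$ modulo units.

Take $\xi=\chi^c|\cdot|^{\varepsilon}$, divide by $L(0,\xi\chi^*)$, and let $\varepsilon\to0^+$. By Abel's theorem, the left side tends to the limit \eqref{eq:limit}. We have $L(0,\chi^c\chi)=L(0,\chi,\As^+)L(0,\chi,\As^-)$, $M^c=M^\vee$ and $N^c=N^\vee$. So the right side tends to
\[
A(1)\,L(0,\chi,\As^\epsilon)L(0,\chi\times N^\vee)/L(\half,\chi\times M^\vee).
\]
Comparing the two limits gives $A(1)=R(s,\tau,N)\ell^\circ$.

Now let $r$ be arbitrary, with $\tau$ induced from $\chi_1,\dots,\chi_r$. If $\Wh$ is normalized on the spherical vector, both sides are power series in $q^{-s}$ whose coefficients are Laurent polynomials in the $\chi_i$. We may therefore assume that the $\chi_i$ are general, with $\Re\chi_1\gg\dots\gg\Re\chi_r$. The Jacquet integral of $\tau$ then converges, and its spherical value is $\prod_{i<j}L(1,\chi_i\chi_j^{-1})^{-1}$. Taking it for $\Wh$ writes $\cJ_s$ as an iteration of $r$ integrals of rank one, with spherical value
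\[
\ell^\circ\prod_{i=1}^rR\Big(s,\chi_i,N\boxplus\mathop{\boxplus}_{j>i}\big(\chi_{j,s}\boxplus(\chi_{j,s})^*\big)\Big)=\ell^\circ R(s,\tau,N)\prod_{i<j}L(1,\chi_i\chi_j^{-1})^{-1}.\qedhere
\]
\end{proof}

\subsection{Global unfolding}

\begin{prop}\label{prop:Eis}
Let $\pi$ be a space of automorphic forms on $\U(W)$ which is a quotient of $\otimes'_v\pi_v$, with $\pi_v$ irreducible of base-change $N_v$ for almost all $v$. Assume that $\cP(\sigma,\pi)\neq0$, and let $\tau$ be a cuspidal representation of $G_r$. Then there are a set $S$, vectors $\varphi\in\sigma$ and $\phi\in\nu^\vee$, and an entire section $f_s$ of $I(\tau_s\boxtimes\pi)$ such that
\[
\int_{[H]}E(h,f_s)\varphi(h)\theta^\vee(h,\phi)\,dh=R^S(s,\tau,N),\qquad\Re s\gg0 .
\]
\end{prop}

\begin{proof}
Since $\varphi$ decreases rapidly and $[U_l]$ is compact, we may unfold the Eisenstein series. By the Bruhat decomposition, the $H(F)$-orbits of isotropic subspaces of dimension $r$ in $W'$ have representatives
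\[
X'=\langle x_i:i\in I\rangle\oplus\langle x_j^*:j\in J\rangle\oplus Z,
\]
with $I,J\subset\{1,\dots,l\}$ disjoint and $Z\subset V$ isotropic. The contribution of $X'$ contains, as an inner integral, the integral of $\varphi\theta^\vee$ over $[H\cap N(X')]$. Put $e(i)=1$ on $I$, $e(i)=-1$ on $J$, and $e(i)=0$ elsewhere.

If $e(i)>e(i+1)$ for some $i$, then $N(X')$ contains the $i$-th simple root subgroup of $U_l$. If $e(l)=1$, it contains the centre of the Heisenberg group. Each of these subgroups acts on $\varphi\theta^\vee$ by a non-trivial character, so the contribution vanishes. There remain the orbits with $I=\emptyset$ and $J=\{1,\dots,r-\dim Z\}$.

If $Z\neq0$, then $e(l)=0$. The image of $H\cap N(X')$ in the Jacobi group of $V$ is $Z\rtimes N(Z)$, where $N(Z)\subset\U(V)$ is the unipotent radical of the stabilizer of $Z$. Integration of $\theta^\vee$ over $[Z]$ keeps only the term indexed by $0\in Z^*$ in the mixed model. This term is left $N(Z)(\bA)$-invariant, so the contribution vanishes by the cuspidality of $\varphi$.

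Only $X'=X^*$ is left. Its stabilizer is $N_r\times H_0$, so the period is the adelic integral $\cJ_s(\ell)$ with $\ell=\cP(\sigma,\pi)$. This $\ell$ has moderate growth, because automorphic forms do. Applying Lemma~\ref{lem:unram} at the places outside $S$, one at a time, we get $R^S(s,\tau,N)$ times the same integral over $N(X)(F_S)$.

Choose $w\in\tau\boxtimes\pi$, $\varphi$ and $\phi$ with $(\Wh\otimes\ell)(w\otimes\varphi\otimes\phi)\neq0$. At $S$, take $f_s$ supported in the open cell, with $f_s(u)=\xi(u)w$ and $\xi\in C_c^\infty(N(X)(F_S))$ close to the Dirac measure. The last integral is then a non-zero constant, and we rescale.
\end{proof}

\section{Iterated residues and relevance}\label{sec:res}

We return to arbitrary $V$ and $W$. Let $\pi$ be a cuspidal representation of $\U(W)$ with parameter $N$, such that $\cP(\sigma,\pi)\neq0$.

\subsection{Virtual relevance}
We work in the free abelian group on the unitary cuspidal representations, and write $P\geq0$ if all the coefficients of $P$ are non-negative. The system \eqref{eq:relevant} reads
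\begin{equation}\label{eq:virtual}
M_k=P_{k-1}+Q_k,\qquad N_k=P_k+Q_{k-1}\qquad(k\geq1).
\end{equation}
Solving downwards, we see that it has a unique solution with $P_k=Q_k=0$ for large $k$. The pair is relevant exactly when all $P_k,Q_k\geq0$. Cancelling the common shifts in \eqref{eq:R} gives
\[
R^S(s,\tau,N)=\frac1{L^S(1+2s,\tau,\As^\epsilon)}\prod_{j\geq0}\frac{L^S(s+\frac{1-j}2,\tau\times P_j^\vee)}{L^S(s+1+\frac j2,\tau\times Q_j^\vee)} .
\]

\begin{lemma}\label{lem:pole}
Let $k\geq0$. If $P_j=0$ for $j>k$, and $\tau$ has positive coefficient in $P_k$, then $R^S(s,\tau,N)$ has a pole at $s=\frac{k+1}2$.
\end{lemma}

\begin{proof}
The factor attached to $P_k$ is evaluated at $1$. The order of its pole is the coefficient of $\tau$ in $P_k$ \cite{JS,Sha}. Every other factor is evaluated at a real point $\geq\frac32$, where its Euler product converges absolutely.
\end{proof}

This lemma holds for any parameter in place of $N$.

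\subsection{Taking one residue}
Proposition~\ref{prop:Eis} requires $\sigma$ to live on the smaller group. To arrange this, put $r_0=\max(0,\frac12(\dim V-\dim W))$, and fix a cuspidal representation $\kappa$ of $G_{r_0}$. Let $\pi'$ be a discrete automorphic representation of $\U(W_1)$, with $W_1\supset W$ in the same tower. Let $\cE_u(\pi')$ be the space of Eisenstein series induced from $\kappa_u\boxtimes\pi'$. If $r_0=0$, it is $\pi'$ itself.

We say that $\pi'$ is \emph{linked} if $\cP(\sigma,\cE_u(\pi'))$ is not identically zero in $u$. We say that $\pi'$ is \emph{negative} if the cuspidal components of its constant terms are supported on data
\begin{equation}\label{eq:negative}
\rho_{1,-t_1}\boxtimes\dots\boxtimes\rho_{p,-t_p}\boxtimes\pi_0,\qquad t_i\geq1,
\end{equation}
with $\rho_i$ and $\pi_0$ unitary cuspidal. Polynomial factors are allowed. The representation $\pi$ is negative, with $p=0$, and it is linked by (U4).

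\begin{prop}\label{prop:step}
Let $\pi'$ be linked and negative, with parameter $N'$. Let $(P'_j,Q'_j)$ solve \eqref{eq:virtual} for $(M,N')$. Suppose that $P'_j=0$ for $j>k$, and that $\tau$ has positive coefficient in $P'_k$. Put $s_0=\frac{k+1}2$.
\begin{enumerate}
\item Some Eisenstein series induced from $\tau_s\boxtimes\pi'$ has a pole at $s_0$.
\item If $k\geq1$, then $I(\tau_{s_0}\boxtimes\pi')$ has an irreducible quotient $\pi''$ which is discrete, linked and negative. Its parameter is $N'+\tau[k+2]-\tau[k]$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $u$ with $\Re u\gg0$, outside a countable set. We may then assume the following:
\begin{itemize}
\item $\cP(\sigma,\cE_u(\pi'))\neq0$;
\item $I(\kappa_u\boxtimes\pi')$ is irreducible at every finite place \cite{Sau};
\item the global operator exchanging $\tau_s$ and $\kappa_u$ is holomorphic at $s=s_0$;
\item so is $\Lambda(s)=L^S(1+s-u,\tau\times\kappa^\vee)L^S(1+s+u,\tau\times\kappa^c)$.
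\end{itemize}
By Proposition~\ref{prop:Eis} applied to $\cE_u(\pi')$, some Eisenstein series induced from $\tau_s\boxtimes\kappa_u\boxtimes\pi'$ has period $R^S(s,\tau,N')/\Lambda(s)$ against $\sigma$. By Lemma~\ref{lem:pole}, this period has a pole at $s_0$.

By the functional equation, the same is true of a series induced from $\kappa_u\boxtimes\tau_s\boxtimes\pi'$, with a section holomorphic at $s_0$. Eisenstein series are meromorphic as continuous maps into the functions of uniform moderate growth \cite{Lap}. So we may take the section flat and $K$-finite, and Laurent expansion commutes with the period.

Let $\cR$ be the span of the Laurent coefficients of negative degree at $s_0$ of the $K$-finite Eisenstein series induced from $\tau_s\boxtimes\pi'$. Since $\Re u\gg0$, the outer summation in the series above converges for $s$ near $s_0$. Hence its coefficients of negative degree lie in $\cE_u(\cR)$, and $\cP(\sigma,\cE_u(\cR))\neq0$. In particular $\cR\neq0$, which proves (1).

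Now let $k\geq1$. We use the formula for the constant terms of an Eisenstein series induced from $\tau_s\boxtimes\pi'$ \cite[\S6]{BL}. Each cuspidal component is a sum of intertwining operators applied to cuspidal components of the inducing form. Each of these operators inserts either $\tau_s$ or $\tau^*_{-s}$ among the blocks of \eqref{eq:negative}, and preserves the order and the signs of those blocks.

An operator inserting $\tau_s$ is a product of operators on general linear groups which exchange $\tau_s$ and $\rho_{i,-t_i}$, or of their derivatives. In the right half-plane, such an operator has poles only on $\Re(s+t_i)=1$ \cite{MW1}. These terms are therefore holomorphic at $s_0$. The cuspidal components of $\cR$ thus come only from insertions of $\tau^*_{-s_0}$, and they again have the form \eqref{eq:negative}. By Langlands' criterion \cite[I.4.11]{MW2}, $\cR$ consists of square-integrable forms.

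It follows that $\cR$ is a direct sum of irreducible negative discrete representations, and one of them, say $\pi''$, is linked. The filtration of $\cR$ by Laurent degree has graded pieces which are quotients of $I(\tau_{s_0}\boxtimes\pi')$. As $\cR$ is semisimple, $\pi''$ is such a quotient too. Finally $\tau^*=\tau$, and $\tau_{s_0}+\tau_{-s_0}=\tau[k+2]-\tau[k]$. This determines the parameter of $\pi''$ by (C1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relevance}}

\subsubsection{Relevance}
Let $k\geq1$, and suppose that $P_j\geq0$ for all $j\geq k$. We show that $Q_{k-1}\geq0$.

By \eqref{eq:virtual}, replacing $N'$ by $N'+\tau[j+2]-\tau[j]$ subtracts $\tau$ from $P'_j$, adds it to $Q'_{j+1}$, and changes nothing else. Starting from $\pi$, we can therefore apply Proposition~\ref{prop:step} to each summand of the $P_j$ with $j\geq k$, in order of decreasing $j$. We reach a discrete automorphic representation with parameter
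\[
N+\sum_{j\geq k}\big(P_j[j+2]-P_j[j]\big).
\]
The coefficient of $[k]$ in this parameter is $N_k-P_k=Q_{k-1}$. By (C1), $Q_{k-1}\geq0$.

Exchanging $\sigma$ and $\pi$ replaces $(M,N)$ by $(N^\vee\otimes\mu,M^\vee\otimes\mu)$, and $(P_j,Q_j)$ by $(Q_j^\vee\otimes\mu,P_j^\vee\otimes\mu)$. So if $Q_j\geq0$ for all $j\geq k$, then $P_{k-1}\geq0$. Descending induction on $k$ proves assertion (1).

\subsubsection{The central value}
By the same symmetry, we may assume that $N$ is generic. Assertion (1) gives $N=P_1\boxplus Q_0$ and $M=P_1[2]\boxplus P_0$. Applying Proposition~\ref{prop:step} to the summands of $P_1$, we obtain a linked and negative quotient $\pi'$ of $I(P_1|\det|\boxtimes\pi)$, with parameter $N'=P_1[3]\boxplus Q_0$. Let $\tau$ be a summand of $P_0$. By Proposition~\ref{prop:step}(1), some Eisenstein series induced from $\tau_s\boxtimes\pi'$ has a pole at $\half$.

Let $\mathcal M(s):I(\tau_s\boxtimes\pi')\to I(\tau^*_{-s}\boxtimes\pi')$ be the intertwining operator. As above, the terms of the cuspidal components which insert $\tau_s$ are holomorphic at $\half$. The other terms are obtained from $\mathcal M(s)$ by moving $\tau^*_{-s}$ past blocks $\rho_{i,-1}$. These moves have parameter $1-s$, so they are holomorphic at $s=\half$. An automorphic form is determined by its cuspidal components, so $\mathcal M(s)$ has a pole at $\half$. Write
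\begin{equation}\label{eq:M}
\mathcal M(s)=\frac{L(s-1,\tau\times P_1^\vee)\,L(s,\tau\times Q_0^\vee)\,L(2s,\tau,\As^\epsilon)}{L(s+2,\tau\times P_1^\vee)\,L(s+1,\tau\times Q_0^\vee)\,L(2s+1,\tau,\As^\epsilon)}\bigotimes_v\mathcal N_v(s),
\end{equation}
where $\mathcal N_v$ is normalized by the $L$-factors of $N'_v$.

We claim that each $\mathcal N_v$ is holomorphic at $\half$. The exponents of $P_{1,v}|\det|$ lie in $(\half,\frac32)$, and $\pi_v$ is almost tempered. So $\pi'_v$ is a Langlands quotient with parameter $N'_v$. Group its exponents into triples $(e+1,e,e-1)$, one for each constituent $\delta'_e$ of $P_{1,v}$ with $\delta'$ square-integrable and $0<e<\half$. Then $\pi'_v$ is a subquotient of a representation induced from
\begin{itemize}
\item the twisted Speh representations $\delta'[3]_e$;
\item tempered blocks twisted by real exponents in $[-1,1]$;
\item a tempered representation of a smaller unitary group.
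\end{itemize}
Indeed, this is clear if each Speh representation is replaced by its standard module, and the other constituents of that module have Langlands exponents of strictly smaller norm.

At $s=\half$, the representation $\tau_{s,v}$ is induced from blocks $\delta_z$ with $\delta$ tempered and $0<\Re z<1$. By multiplicativity, it suffices to treat each operator of relative rank one. The reflection of $\delta_z$ converges, because $\Re z>0$. By \cite[\S I.6]{MW1}, the normalized operator exchanging twisted tempered blocks $\delta_z$ and $\delta'_{z'}$ has poles only where $L(1+z-z',\delta\times\delta'^\vee)$ does. This forces $\Re(z-z')\in\{-1,-\frac32,\dots\}$. Among our factors, that can happen only inside the operator exchanging $\delta_z$ and $\delta'[3]_e$, and only when $\Re z=e$. On the line $\Re z=e$, this last operator is unitary up to an $\varepsilon$-factor, since $\delta$ and $\delta'[3]$ are unitary. It is therefore holomorphic there. The claim follows.

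In \eqref{eq:M}, the denominator is finite and non-zero at $\half$. The only possible pole of the numerator is a simple pole of $L(2s,\tau,\As^\epsilon)$. Hence $L(\half,\tau\times Q_0^\vee)\neq0$. As $\tau$ was any summand of $P_0$, we get $L(\half,P_0\times Q_0^\vee)\neq0$.

It remains to deduce (c). Let $a$ be the number of summands of $P_1$. In the quotient in (c), the factors evaluated at integers when $s=0$ contribute a pole of order $2a$ to both numerator and denominator. The factor $L(s+\half,P_0^\vee\times P_1)$ occurs in both and cancels. So the order of the quotient at $s=0$ is that of $L(s+\half,P_0^\vee\times Q_0)$, which is zero by the functional equation. \qed

\end{document}
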